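\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\med}{\operatorname{med}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\dn}{{\downarrow}}

\begin{document}

\title[Medians and cubings]{From coarse medians to CAT(0) cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every geodesic coarse median space of finite rank the hull of a finite set is uniformly quasi-isometric, compatibly with the median, to the CAT(0) cube complex dual to a space with walls. For a geodesic median space of finite rank we cubulate the whole space at every scale, and deduce that its Assouad--Nagata dimension is at most its rank.
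\end{abstract}
\maketitle

\section*{Introduction}

A geodesic space is called \emph{coarse median} if it carries a coarsely Lipschitz ternary operation which, on each finite set, agrees with the median of a CAT(0) cube complex up to an error depending on the size of the set. The \emph{rank} bounds the dimension of these complexes. The notion is due to Bowditch \cite{B1}, and it covers hyperbolic groups, cocompactly cubulated groups and mapping class groups.

The definition describes finite sets and not the region that they span: two points can be modelled by a single edge, however complicated the interval between them. In \cite{BHS}, Behrstock, Hagen and Sisto proved that in a hierarchically hyperbolic space the whole hull of a finite set is modelled by a CAT(0) cube complex. This underlies their quasiflats theorem and the bicombings of \cite{DMS}. Bowditch \cite{B2} extended the result to coarse median spaces with a suitable family of projections to hyperbolic spaces. For general coarse median spaces it has been imposed as an extra hypothesis, called having \emph{quasicubical intervals} in \cite{HHP} and being \emph{locally quasicubical} in \cite{PZ}. To our knowledge the following question has remained open, even for two points.
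\begin{center}\emph{``Is the hull of a finite set in a coarse median space of finite rank\\ always uniformly quasi-isometric to a CAT(0) cube complex?''}\end{center}
We will show that the answer is yes. We build walls from the median alone, and then apply the cubulation of spaces with walls due to Chatterji and Niblo \cite{CN} and Nica \cite{Ni}.

\begin{thm}\label{hulls}
Let $X$ be a geodesic coarse median space of rank at most $n$, where $n\ge2$. For every $p$ there is a constant $\lambda$ with the following property. For any set $A$ of $p$ points of $X$ there are a finite CAT(0) cube complex $Q$, of dimension at most $(p-1)(4n)^n$, and a $\lambda$-quasimedian map $X\to Q^0$ which restricts to a $(\lambda,\lambda)$-quasi-isometry $\hull(A)\to Q^0$.
\end{thm}

The constant $\lambda$ depends only on $p$ and on the parameters of the coarse median, and no local finiteness is assumed. In the hierarchically hyperbolic case the dimension of $Q$ can be taken to be at most the rank; we do not obtain that bound here.

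One cannot cubulate all of $X$ in finite dimension (Example~\ref{hyp}). For a genuine median space one can. Such a space carries a measure on its walls \cite{CDH}, and we show that the measure can be replaced by a discrete family.

\begin{thm}\label{global}
For every $n\ge1$ there are constants $\alpha,\beta$ with the following property. Let $Y$ be a geodesic median space of rank at most $n$ and let $r>0$. Then there is a family $\cS$ of convex walls in $Y$ such that the set $\cS(x,y)$ of those separating $x$ from $y$ satisfies
$$\frac{d(x,y)}{\beta r}-1\ \le\ |\cS(x,y)|\ \le\ \alpha\Big(\frac{d(x,y)}{r}+1\Big).$$
The dual cube complex $Q$ has dimension at most $n$, and the natural map $Y\to Q^0$ is a surjective, median preserving quasi-isometry.
\end{thm}

\begin{cor}\label{nagata}
A geodesic median space of rank $n$ has Assouad--Nagata dimension at most $n$. In particular so does every $n$-dimensional CAT(0) cube complex.
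\end{cor}

Wright \cite{W} proved that the asymptotic dimension of a CAT(0) cube complex is at most its dimension. The corollary adds linear control, and extends his theorem to median spaces.

Both theorems come from cutting the walls into layers. A new layer starts once we have passed a cube of top dimension. Each layer is then made of pieces of smaller dimension, and non-adjacent layers do not cross. This device is adapted from Wright's ranking of hyperplanes by the corners containing them. We use it at an arbitrary scale, and in a setting where no hyperplanes are given.

\section{Basic definitions}\label{basics}

A \emph{wall} in a set is a partition of it into two non-empty \emph{half-spaces}. Two walls \emph{cross} if each half-space of one meets each half-space of the other. A \emph{space with walls} is a set with a family of walls, only finitely many of which separate any two points. Its \emph{intersection number} is the supremum of the sizes of pairwise crossing subfamilies. A \emph{section} chooses a half-space of each wall, and it is \emph{admissible} if any two chosen half-spaces meet. A point $y$ gives the \emph{special} section $\sigma_y$, which chooses the half-spaces containing $y$.

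\begin{thm}[\cite{CN,Ni}, after Sageev \cite{S}]\label{dual}
The admissible sections differing from a special section on finitely many walls are the vertices of a CAT(0) cube complex $Q$. If the intersection number is finite it equals $\dim Q$. The combinatorial distance between two vertices is the number of walls on which they differ, and the median of three vertices is given by majority vote.
\end{thm}

A \emph{median algebra} is a set with a ternary operation $\mu$, isomorphic to a subset of some $\{0,1\}^I$ closed under majority vote. Its \emph{convex walls} are the partitions given by homomorphisms onto $\{0,1\}$, and its \emph{rank} is their intersection number. We use the following standard facts \cite{R,B1}. Convex walls separate points, and each is determined by its trace on a generating set. Finitely generated median algebras are finite, and rank does not increase on passing to a subalgebra. A finite median algebra is the vertex set of the complex dual to its convex walls.

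A \emph{median space} is a metric space in which any three points have a unique point lying between each two of them. It is a median algebra. The walls of any finite subalgebra carry positive weights such that $d(x,y)$ is the total weight of the walls separating $x$ from $y$; see \cite{CDH,B3}.

Dilworth's theorem \cite{D} says that a finite poset whose antichains have at most $n$ elements can be partitioned into $n$ chains. We apply it to walls separating a point $x$ from a point $y$, ordered by inclusion of the sides containing $y$. Incomparable walls of this kind cross, so in rank at most $n$ they form $n$ chains.

A map $\mu:X^3\to X$ on a geodesic space is a \emph{coarse median of rank at most $n$} if there are constants $K\ge1$ and $H_1,H_2,\dots$ such that:
\begin{itemize}
\item[(C1)] $d(\mu(x,y,z),\mu(x',y',z'))\le K\big(d(x,x')+d(y,y')+d(z,z')+1\big)$.
\item[(C2)] Any $x_1,\dots,x_p\in X$ have a \emph{model}: a finite median algebra $\Pi$ of rank at most $n$, points $\bar x_1,\dots,\bar x_p\in\Pi$, and a map $f:\Pi\to X$ with $d(f\bar x_i,x_i)\le H_p$ and $d(f\mu(u,v,w),\mu(fu,fv,fw))\le H_p$ for all $u,v,w\in\Pi$.
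\end{itemize}
A map is \emph{$\lambda$-quasimedian} if it commutes with medians up to an error of $\lambda$. We assume $n\ge2$. The letter $C$ denotes constants, varying from line to line, that depend only on $n$, $K$ and the $H_p$ unless we say otherwise.

A \emph{term} is an expression built from variables using $\mu$. It can be evaluated both in $X$ and in a model. We write
$$\langle y_1;x\rangle=y_1,\qquad \langle y_1,\dots,y_k;x\rangle=\mu(\langle y_1,\dots,y_{k-1};x\rangle,y_k,x).$$
If all the $y_i$ are on the same side of a wall of the model then so is $\langle y_1,\dots,y_k;x\rangle$; otherwise it is on the side of $x$. The \emph{hull} of $A=\{a_1,\dots,a_p\}$ is
$$\hull(A)=\{\langle a_1,\dots,a_p;x\rangle : x\in X\}.$$
For $p=2$ this is the usual coarse interval.

The next lemma transfers statements about walls to $X$. Versions for identities appear in \cite{Z,NWZ}. We need the multiplicative constant to be independent of the number of points.

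\begin{lemma}\label{transfer}
Let $A_k=4^{k+1}K$. Take a model for $p$ points of $X$, and let $s,t,s_1,t_1,\dots,s_k,t_k$ be terms in these points with at most $q$ occurrences of $\mu$ each. Suppose that every wall of the model separating $s$ from $t$ separates some $s_j$ from $t_j$. Then in $X$
$$d(s,t)\le A_k\max_j d(s_j,t_j)+C,$$
where $C$ depends also on $p,q,k$. For $k=0$ the maximum is read as $0$.
\end{lemma}

\begin{proof}
By (C1) and (C2), the value of each term in $X$ is within $C$ of the image under $f$ of its value in $\Pi$. Let $\Sigma$ be the subalgebra of $\Pi$ generated by the values of the $2k+2$ terms. It has at most $4^{k+1}$ walls. Join $s$ to $t$ by a combinatorial geodesic in $\Sigma$, and let $xy$ be one of its edges. The wall of $\Sigma$ dual to $xy$ is the trace of a wall of $\Pi$ separating $s$ from $t$, so it separates some $s_j$ from $t_j$. Then $\{x,y\}=\{\mu(x,y,s_j),\mu(x,y,t_j)\}$, whence $d(fx,fy)\le Kd(fs_j,ft_j)+K+2H_p$. Now sum over the edges.
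\end{proof}

We say that $d(s,t)$ \emph{counts} the walls separating $s$ from $t$. Thus one distance is linearly bounded by finitely many others whenever each wall it counts is counted by one of them. We call this \emph{checking on walls}. In such a check we label the two sides of a wall $0$ and $1$, and we may ignore walls counted by a distance already known to be bounded. For instance $\mu$ is symmetric up to $C$, and $d(\mu(x,x,y),x)\le C$.

\section{Cubulating hulls}\label{coarse}

In this section we prove Theorem~\ref{hulls}. We first show that a bounded set has a gate which is spanned by $n$ of its points. We then use gates to cut an interval into layers, construct real valued quasimedian functions by induction on the rank, and take their level sets as walls.

A statement close to the first lemma, with errors that are small relative to the size of the set, is used in \cite{SW}. Here the error must be independent of the set.

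\begin{lemma}\label{gate}
For every non-empty bounded set $U\subset X$ and every $b\in X$ there are $u_1,\dots,u_n\in U$ such that $g=\langle u_1,\dots,u_n;b\rangle$ satisfies $d(g,\mu(g,u,b))\le C$ for all $u\in U$.
\end{lemma}

\begin{proof}
Let $\cG$ be the set of points $\langle u_1,\dots,u_n;b\rangle$ with $u_i\in U$. Put
$$\delta(g)=\sup_{u\in U}d(g,\mu(g,u,b)),\qquad D=\inf_{g\in\cG}\delta(g).$$
The function $\delta$ is finite and coarsely Lipschitz, and we must bound $D$. Fix an integer $M\ge2A_n^2$ and let $N=nM$. Choose $g_0=\langle u_1,\dots,u_n;b\rangle\in\cG$ with $\delta(g_0)\le D+1$. For $1\le i\le N$ choose $y_i\in U$ such that $g_i=\mu(g_{i-1},y_i,b)$ satisfies $d(g_{i-1},g_i)\ge\delta(g_{i-1})-1$. Cut a geodesic from $g_0$ to $g_N$ into $M$ equal steps, with vertices $g_0=v_0,v_1,\dots,v_M=g_N$. Take a model for $b$, the $u_j$, the $y_i$ and $v_1,\dots,v_{M-1}$, and regard each $g_i$ as the term $\langle u_1,\dots,u_n,y_1,\dots,y_i;b\rangle$.

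We first claim that $g_i$ is within $C$ of $\cG$. Choose a minimal non-empty subfamily $S$ of $u_1,\dots,u_n,y_1,\dots,y_i$ such that $\langle S;b\rangle=g_i$ in the model. If $|S|\ge3$, then for each $s\in S$ some wall separates $b$ and $s$ from the rest of $S$, and any two of these walls cross. So $|S|\le n$ in all cases, and Lemma~\ref{transfer} proves the claim. It follows that
\begin{equation}\label{long}
d(g_{i-1},g_i)\ge D-C\qquad(1\le i\le N).
\end{equation}

If $g_{i-1}$ is on the $b$-side of a wall then so is $g_i$. The walls separating $g_0$ from $g_N$ therefore separate $g_0$ from $b$. Partition them into $n$ chains. In a given chain the smallest $b$-side contains some $y_i$. Hence all the $b$-sides in that chain contain $y_i$, and all its walls separate $g_0$ from $\mu(g_0,y_i,b)$. Lemma~\ref{transfer} gives
$$d(g_0,g_N)\le A_n(D+1)+C.$$

Define the \emph{position} of a point in a chain to be the number of $b$-sides of that chain which contain it. The positions of $g_0,\dots,g_N$ are non-decreasing. Call $i$ \emph{bad} if, in some chain, the position of some $v_j$ is strictly between those of $g_{i-1}$ and $g_i$. At most $n(M-1)$ indices are bad, so some $i$ is not. For this $i$, the walls of any one chain which separate $g_{i-1}$ from $g_i$ are all crossed by a single step $v_{j-1}v_j$. Thus $n$ steps cross all the walls separating $g_{i-1}$ from $g_i$, and
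$$d(g_{i-1},g_i)\le A_n\,d(g_0,g_N)/M+C\le D/2+C.$$
Together with \eqref{long} this bounds $D$.
\end{proof}

Now fix $a,b\in X$ and write $\pi y=\mu(a,b,y)$. Define the \emph{excess} of $y$ over $y'$ by
$$e(y,y')=d\big(\pi y,\mu(a,\pi y,y')\big).$$
It counts the walls with $a=y'=0$ and $b=y=1$.

Given $y_1,\dots,y_m\in X$, let $t_i$ be the distance between $\langle a,y_1,\dots,y_m;b\rangle$ and the same term with $y_i$ omitted. It counts the walls which have $y_i$ and $b$ on one side, and $a$ and the other $y_j$ on the other side. We call these walls \emph{private to $y_i$}. Put
$$w_m(a,b)=\sup_{y_1,\dots,y_m}\ \min_i t_i .$$
One should think of $w_m(a,b)$ as the side length of the largest $m$-cube between $a$ and $b$. Walls private to different $y_i$ cross, so among any $n+1$ points one has no private wall in the model. Also every private wall separates $a$ from $b$. Hence
\begin{equation}\label{breadth}
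w_{n+1}(a,b)\le C,\qquad w_m(a,b)\le C(1+d(a,b))\quad(m\le n).
\end{equation}

Adapting terminology from \cite{HHP}, we call $\phi:X\to[0,\ell]$ a \emph{$\lambda$-contraction from $a$ to $b$} if
\begin{itemize}
\item $\phi(a)\le\lambda$ and $\phi(b)\ge\ell-\lambda$;
\item $|\phi(x)-\phi(y)|\le\lambda$ whenever $d(x,y)\le1$;
\item $|\phi(\mu(x,y,z))-\med(\phi(x),\phi(y),\phi(z))|\le\lambda$ for all $x,y,z$.
\end{itemize}
Here $\med$ is the median of three real numbers. Such a function satisfies $|\phi(x)-\phi(y)|\le\lambda(d(x,y)+1)$ and $|\phi(y)-\phi(\pi y)|\le2\lambda$.

\begin{lemma}\label{layers}
Let $1\le m\le n$ and suppose that $w_{m+1}(a,b)\le R$. There are constants $L$ and $E$, depending on $R$ but not on $a,b$, points $a=x_0,x_1,\dots,x_N$, points $u_{kj}=\mu(x_k,y_{kj},b)$ for $0\le k<N$ and $1\le j\le n$, and a $4$-contraction $i:X\to\{0,\dots,N\}$ from $a$ to $b$, such that
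\begin{itemize}
\item[(i)] $x_{k+1}=\pi\langle u_{k1},\dots,u_{kn};b\rangle$ and $w_m(x_k,u_{kj})\le L$;
\item[(ii)] $d(x_N,b)\le E$;
\item[(iii)] $e(x_k,y)\le E$ if $k<i(y)$, and $e(y,x_k)\le E$ if $k\ge i(y)+3$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose $L$ below; the constants $C$ do not depend on it. Given $x_k$, let
$$U_k=\{u=\mu(x_k,y,b): y\in X,\ w_m(x_k,u)\le L\}.$$
This set is bounded, and it is non-empty for large $L$ by \eqref{breadth}. Lemma~\ref{gate} provides $u_{k1},\dots,u_{kn}\in U_k$, and we define $x_{k+1}$ by (i). Each $x_k$ equals $a$ or is in the image of $\pi$, so $d(x_k,\pi x_k)\le C$. We may therefore ignore walls with $a=b\ne x_k$. Checking on walls gives
\begin{equation}\label{mono}
e(x_k,x_{k+1})\le C,\qquad e(u,x_{k+1})\le C\quad(u\in U_k).
\end{equation}

\smallskip
\emph{A dichotomy.} We claim that there is $\varepsilon=C(1+R)$ such that, if $L$ is large, then for every $y\in X$
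\begin{equation}\label{dich}
e(y,x_{k+1})\le\varepsilon\quad\text{or}\quad e(x_k,y)\le\varepsilon .
\end{equation}
Let $u=\mu(x_k,y,b)$. Every wall counted by $e(y,x_{k+1})$ is counted by $e(u,x_{k+1})$. So if $u\in U_k$, the first alternative follows from \eqref{mono}.

Otherwise there are $y_1,\dots,y_m$ whose distances $t_j$, computed for the pair $(x_k,u)$, all exceed $L$. Put $z_0=x_k$ and $z_j=\mu(a,y,y_j)$ for $1\le j\le m$. As $w_{m+1}(a,b)\le R$, the walls private to some $z_j$, for the pair $(a,b)$, are counted by a distance at most $R$.

Suppose that $j\ge1$, and take a wall private to $y_j$ for $(x_k,u)$, with $x_k=0$ and $u=1$. Then $y=b=1$, so $a=0$, and $z_l=y_l$ on this wall for all $l\ge1$. The wall is thus private to $z_j$. This gives $L<C(1+R)$, which is false for large $L$. So $j=0$. A wall counted by $e(x_k,y)$ has $a=y=0$ and $b=x_k=1$, so it is private to $z_0$. Hence $e(x_k,y)\le C(1+R)$, which proves \eqref{dich}. We enlarge $\varepsilon$ so that it also exceeds the constants in \eqref{mono}, and bounds $e(a,y)$ and $e(y,b)$, which count no walls.

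\smallskip
\emph{The layers are thick.} Checking on walls provides an increasing function $\theta(t)=C(1+t)\ge t$ such that:
\begin{itemize}
\item if $e(y,y')\le t$ and $e(y',y'')\le t$, then $e(y,y'')\le\theta(t)$;
\item if $e(y,v)\le t$ and $d(y,y')\le1$, then $e(y',v)\le\theta(t)$;
\item if two of $e(x,v),e(y,v),e(z,v)$ are at most $t$, then $e(\mu(x,y,z),v)\le\theta(t)$, and likewise with the arguments of $e$ reversed.
\end{itemize}
Put $\varepsilon_1=\theta(\varepsilon)$, $\varepsilon_2=\theta(\varepsilon_1)$ and $\varepsilon_3=\theta(\varepsilon_2)$.

Let $S$ be large and suppose that $d(x_k,b)>2S$. As $y$ moves in steps of length at most $1$ along a geodesic from $x_k$ to $b$, the point $u=\mu(x_k,y,b)$ moves from near $x_k$ to near $b$ in steps of length at most $2K$. So for some $y$ we have $S\le d(x_k,u)\le S+2K$. If $L$ is large compared with $S$, then $u\in U_k$ by \eqref{breadth}. A wall separating $x_k$ from $u$ has $a=x_k\ne u=b$, so it is counted by $e(x_{k+1},x_k)$ or by $e(u,x_{k+1})$. By \eqref{mono} we get $S\le C(1+e(x_{k+1},x_k))$. We now fix $S$, and then $L$, so that
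\begin{equation}\label{thick}
e(x_{k+1},x_k)>\varepsilon_3
\end{equation}
whenever $d(x_k,b)>2S$. We continue the construction as long as this last inequality holds.

\smallskip
\emph{The index.} Suppose that $x_0,\dots,x_N$ have been constructed. If $e(y,x_k)\le\varepsilon_2$ and $k+2\le N$, then $e(y,x_{k+2})\le\varepsilon$. For otherwise \eqref{dich} gives $e(x_{k+1},y)\le\varepsilon$, contradicting \eqref{thick}. Moreover $e(y,x_k)\le\varepsilon_1$ implies $e(y,x_{k+1})\le\varepsilon_2$, by \eqref{mono}. Induction in steps of two now shows that
$$e(y,x_k)\le\varepsilon_1\ \Longrightarrow\ e(y,x_l)\le\varepsilon\quad\text{for all }k+2\le l\le N.$$
In particular the errors do not accumulate.

Let $i(y)$ be the least $k<N$ with $e(y,x_{k+1})\le\varepsilon$, and let $i(y)=N$ if there is none. Then (iii) holds with $\varepsilon$ in place of $E$, by \eqref{dich} and the implication just proved. In the other direction,
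\begin{equation}\label{conv}
e(y,x_k)\le\varepsilon_1\Rightarrow i(y)\le k+1,\qquad e(x_k,y)\le\varepsilon_1\Rightarrow i(y)\ge k-3.
\end{equation}
The first of these is immediate from the same implication. For the second, $i(y)\le k-4$ would give $e(y,x_{k-1})\le\varepsilon$, contradicting \eqref{thick}.

We have $i(a)=0$ and $i(b)\ge N-3$. If $d(y,y')\le1$ and $k=i(y)+3\le N$, then $e(y',x_k)\le\varepsilon_1$, so $i(y')\le i(y)+4$. This bound is trivial if $k>N$. The same argument shows that if two of $x,y,z$ have index at most $j$, then $\mu(x,y,z)$ has index at most $j+4$. If two of them have index at least $j\ge1$, then $e(x_{j-1},\mu(x,y,z))\le\varepsilon_1$, so $\mu(x,y,z)$ has index at least $j-4$ by \eqref{conv}.

Thus $i$ is a $4$-contraction from $a$ to $b$. It follows that $N-3\le4(d(a,b)+1)$, so the construction stops, and we take $E=\max(\varepsilon,2S)$.
\end{proof}

Let $M_0=0$ and $M_m=4nM_{m-1}+1$, so that $M_n\le(4n)^n$.

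\begin{prop}\label{contractions}
For $0\le m\le n$ and $R\ge0$ there are a constant $\lambda$ and a function $\rho$ with the following property. If $w_{m+1}(a,b)\le R$, then there is a list of $M_m$ $\lambda$-contractions from $a$ to $b$ such that $d(\pi y,\pi y')\le\rho(T)$ whenever $|\phi(y)-\phi(y')|\le T$ for all $\phi$ in the list.
\end{prop}

\begin{proof}
We use induction on $m$. In this proof ``bounded'' means bounded in terms of $R$ and the parameters of $X$. If $m=0$, then $d(a,\mu(a,y,b))\le R$ for all $y$. So the image of $\pi$ is bounded, and the empty list will do.

Let $m\ge1$, apply Lemma~\ref{layers}, and write $\pi_{kj}y=\mu(x_k,u_{kj},y)$. By induction each pair $(x_k,u_{kj})$ has a list of $M_{m-1}$ contractions, with uniform constants. For each $k<N$ this gives functions
$$\phi_{ks}:X\to[0,\ell_{ks}],\qquad 1\le s\le nM_{m-1}.$$

A wall separating $\pi_{kj}y$ from $x_k$ has $x_k\ne u_{kj}=y$. Then $u_{kj}=b$ and $x_k=a$, so the wall is counted by $e(y,x_k)$. A wall separating $\pi_{kj}y$ from $u_{kj}$ has $y=x_k\ne u_{kj}$. Then $x_k=a$ and $x_{k+1}=u_{kj}=b$, so the wall is counted by $e(x_{k+1},y)$. Consequently $\phi_{ks}(y)$ is boundedly close to $0$ when $e(y,x_k)$ is bounded, and boundedly close to $\ell_{ks}$ when $e(x_{k+1},y)$ is bounded.

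In particular each $\phi_{ks}$ is a contraction from $a$ to $b$, with bounded constant. By (iii), after changing it by a bounded amount we may assume that
\begin{equation}\label{exact}
\phi_{ks}(y)=\ell_{ks}\ \text{ if }k\le i(y)-2,\qquad \phi_{ks}(y)=0\ \text{ if }k\ge i(y)+3.
\end{equation}
Our list consists of $i$ and the $4nM_{m-1}$ functions
$$\Phi_{cs}=\sum_{k\equiv c\ (\mathrm{mod}\ 4)}\phi_{ks},\qquad c=0,1,2,3,$$
where the range of $\Phi_{cs}$ runs from $0$ to the sum of the corresponding $\ell_{ks}$.

Fix $c$ and $s$. By \eqref{exact}, at any point the summands are maximal up to some place, then one is arbitrary, and the rest vanish. Thus $\phi_{ks}$ is obtained from $\Phi_{cs}$ by subtracting the sum of the earlier $\ell_{k's}$ and truncating to $[0,\ell_{ks}]$. This operation is monotone and $1$-Lipschitz, so
$$\med(\Phi_{cs}x,\Phi_{cs}y,\Phi_{cs}z)=\sum_{k\equiv c}\med(\phi_{ks}x,\phi_{ks}y,\phi_{ks}z).$$
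Let $j$ be the median of $i(x),i(y),i(z)$. Since $|i(\mu(x,y,z))-j|\le4$, the $k$th term on the right equals $\phi_{ks}(\mu(x,y,z))$ when $|k-j|\ge7$. Each remaining term differs from it by a bounded amount. This proves the median condition for $\Phi_{cs}$. The other two conditions follow in the same way. All but boundedly many summands vanish at $a$, are maximal at $b$, and agree at any two points at distance at most $1$.

Finally, suppose that every function in the list differs by at most $T$ at $y$ and $y'$. Then so does every $\phi_{ks}$, and by induction every $d(\pi_{kj}y,\pi_{kj}y')$ is bounded in terms of $T$. Put
$$k_0=\max\big(0,\min(i(y),i(y'))-1\big),\quad k_1=\min\big(N,\max(i(y),i(y'))+3\big).$$
Then $k_1-k_0\le T+4$. By (ii) and (iii), the excess of $x_{k_0}$ over each of $y,y'$ is bounded, as is the excess of each of $y,y'$ over $x_{k_1}$.

Ignoring the walls counted by these four distances, a wall separating $\pi y$ from $\pi y'$ has $x_{k_0}=a\ne b=x_{k_1}$. So it separates $x_k$ from $x_{k+1}$ for some $k_0\le k<k_1$. By (i) it then separates $x_k$ from some $u_{kj}$, and hence $\pi_{kj}y$ from $\pi_{kj}y'$. The number of points and distances involved is bounded in terms of $T$, so Lemma~\ref{transfer} provides $\rho(T)$.
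\end{proof}

We can now define the walls and pass to the dual complex.

\begin{proof}[Proof of Theorem~\ref{hulls}]
Here constants may depend on $p$. Let $A=\{a_1,\dots,a_p\}$, and write $\gamma y=\langle a_1,\dots,a_p;y\rangle$ and $\pi_jy=\mu(a_1,a_j,y)$. By \eqref{breadth}, Proposition~\ref{contractions} applies with $m=n$ to each pair $(a_1,a_j)$ with $j\ge2$. We obtain $M=(p-1)M_n$ functions $\phi_1,\dots,\phi_M$, each a $\lambda_0$-contraction for a uniform $\lambda_0\ge1$.

Take as walls of $X$ the distinct partitions $\{\phi_l\le t\}\sqcup\{\phi_l>t\}$ with $t\in3\lambda_0{\bf Z}$ and both parts non-empty. There are finitely many, and those coming from the same $\phi_l$ are nested. Theorem~\ref{dual} gives a finite CAT(0) cube complex $Q$ of dimension at most $M$. Let $d_Q$ be its combinatorial metric.

The map $y\mapsto\sigma_y$ is coarsely Lipschitz because the $\phi_l$ are. It is $M$-quasimedian, since for each $l$ at most one threshold $t$ separates $\phi_l(\mu(x,y,z))$ from the median of $\phi_l(x),\phi_l(y),\phi_l(z)$. Checking on walls shows that $d(\pi_j\gamma y,\pi_jy)\le C$. Hence $|\phi_l(\gamma y)-\phi_l(y)|\le C$ and $d_Q(\sigma_{\gamma y},\sigma_y)\le C$.

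Next we show that every vertex $\tau$ of $Q$ is close to a special vertex. Among the half-spaces chosen by $\tau$, each $\phi_l$ contributes at most two minimal ones. An admissible section which chooses a half-space also chooses all larger ones. So $\tau$ is the only vertex choosing a certain family of at most $2M$ pairwise intersecting half-spaces.

Any two of these are chosen by a special vertex. For a subfamily of three or more, omit each of three members in turn, take by induction a vertex choosing the remaining ones, and form the median of these three vertices. The result chooses the whole subfamily. Thus $\tau$ is a term of bounded length in special vertices. Evaluating the same term in $X$ gives a point $y$ with $d_Q(\tau,\sigma_y)\le C$.

It remains to bound distances in $\hull(A)$ from above. Since $X$ is geodesic, distinct thresholds between $\phi_l(y)$ and $\phi_l(y')$ give distinct walls. So
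$$|\phi_l(y)-\phi_l(y')|\le3\lambda_0\big(d_Q(\sigma_y,\sigma_{y'})+1\big).$$
By Proposition~\ref{contractions}, each $d(\pi_jy,\pi_jy')$ is bounded in terms of $d_Q(\sigma_y,\sigma_{y'})$. So is $d(\gamma y,\gamma y')$, because a wall of a model separating $\gamma y$ from $\gamma y'$ separates $y$ from $y'$ and $a_1$ from some $a_j$. Now follow an edge geodesic from $\sigma_y$ to $\sigma_{y'}$, and choose a special vertex close to each of its vertices. This gives the linear bound
$$d(\gamma y,\gamma y')\le C\big(d_Q(\sigma_y,\sigma_{y'})+1\big).$$
As $d(\gamma y,y)\le C$ for $y\in\hull(A)$, the theorem follows.
\end{proof}

\section{Cubulating median spaces}\label{median}

In a median space the walls are given, and the task is to select a subfamily. A selection in one interval can be made using Dilworth's theorem. The difficulty is to make one that suits all intervals at once, and the layers accomplish this.

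Let $P$ be a finite poset whose elements have positive weights, and write $\omega$ for the total weight of a subset. Put $\dn w=\{v:v\le w\}$ and $[u,w]=\{v:u\le v\le w\}$. Let $a_0=b_0=1$, $a_m=2a_{m-1}+5$ and $b_m=4mb_{m-1}$.

\begin{lemma}\label{markers}
Suppose that no element of $P$ lies strictly above all members of an antichain of size $m+1$. Then for every $r>0$ there is a subset $\cS\subset P$ such that
\begin{itemize}
\item[(a)] a chain of elements of $\cS$ in an interval of weight at most $r$ has at most $a_m$ elements;
\item[(b)] an interval disjoint from $\cS$ has weight at most $b_mr$;
\item[(c)] $\omega(\dn s)>r$ for every $s\in\cS$.
\end{itemize}
\end{lemma}

\begin{proof}
If $m=0$ then $P$ is an antichain, and we take the elements of weight greater than $r$. Let $m\ge1$. Put $P_0=P$, and let $P_{k+1}$ consist of the elements lying strictly above all members of some antichain of size $m$ in $P_k$. These sets are upward closed and decrease to the empty set. Let $L_k=P_k\setminus P_{k+1}$, and write $R(w)=k$ for $w\in L_k$.

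The layer $L_k$ contains the interval between any two of its comparable elements, and it satisfies the hypothesis for $m-1$. By induction we obtain subsets $\cS_k\subset L_k$. The layers are ordered in the following sense:
\begin{equation}\label{order}
\text{if }u,v\le w\text{ and }R(v)\le R(u)-2,\text{ then }v<u.
\end{equation}
Indeed, $u$ lies above an antichain $B$ of size $m$ in $P_{R(v)+1}$. The element $v$ is not in this upward closed set, so it neither belongs to $B$ nor lies above a member of $B$. All of $B\cup\{v\}$ is strictly below $w$, so it is not an antichain. Hence $v$ lies below a member of $B$.

We add further elements to take care of long runs of thin layers. Define
$$h(w)=\sum_{k\le R(w)-2}\min\big(r,\omega(L_k\cap\dn w)\big).$$
Let $\cS_*$ consist of the minimal elements of the sets $\{h\ge jr\}$ for $j=1,2,\dots$, and let $\cS=\cS_*\cup\bigcup_k\cS_k$. Then (c) holds.

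Fix an interval $[u,w]$ and write $t_k=\min(r,\omega(L_k\cap\dn w))$. By \eqref{order},
\begin{equation}\label{height}
h(v)=\sum_{k\le R(v)-2}t_k\ \text{ for }v\le w,\qquad L_k\cap\dn w\subset[u,w]\ \text{ for }k\ge R(u)+2.
\end{equation}
In particular $h$ is monotone, and $h(w)-h(u)\le3r+\omega([u,w])$.

Suppose that $\omega([u,w])\le r$. The integer $\lfloor h/r\rfloor$ increases strictly along a chain in $\cS_*$, so such a chain in $[u,w]$ has at most $5$ elements. By \eqref{height} and by (c) for $\cS_k$, the interval misses $\cS_k$ when $k\ge R(u)+2$. It also misses $\cS_k$ when $k<R(u)$. Each of the two remaining layers contributes at most $a_{m-1}$ elements to a chain. This proves (a).

Now suppose that $[u,w]$ is disjoint from $\cS$. We claim that $h(w)-h(u)<2r$. If not, let $j=\lfloor h(w)/r\rfloor$ and choose $s\le w$ minimal with $h(s)\ge jr$. Then $s\in\cS_*$ and $h(s)>h(u)+r$. By \eqref{height} this forces $R(s)\ge R(u)+2$, and so $s\in[u,w]$, a contradiction.

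The set $I_k=L_k\cap[u,w]$ is a union of $m$ chains. Each of them lies in an interval of $L_k$ that is contained in $[u,w]$ and so misses $\cS_k$. Therefore $\omega(I_k)\le mb_{m-1}r$, which implies $\omega(I_k)\le mb_{m-1}t_k$. The $t_k$ with $R(u)\le k\le R(w)-2$ add up to less than $2r$, and the top two layers contribute at most $2r$ more. Thus $\omega([u,w])\le4mb_{m-1}r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $\alpha=2na_n$ and $\beta=2nb_n$. We seek a family $\cS$ of convex walls such that
\begin{equation}\label{local}
d(x,y)\le r\Rightarrow|\cS(x,y)|\le\alpha,\qquad d(x,y)>\beta r\Rightarrow\cS(x,y)\ne\emptyset .
\end{equation}

First consider a finite subalgebra $F$ with a base point $o$. For a wall $h$ of $F$ let $h^+$ be the side not containing $o$, and put $h\le k$ if $k^+\subset h^+$. For $x\in F$, the set $P(x)=\{h:x\in h^+\}$ is downward closed, and its incomparable elements cross. Every $\dn k$ is contained in some $P(x)$, so Lemma~\ref{markers} applies with $m=n$. Let $\cS_F$ be the resulting family.

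The walls separating $x$ from $y$ form the sets $P(x)\setminus P(y)$ and $P(y)\setminus P(x)$, of total weight $d(x,y)$. Each set is a union of $n$ chains and contains the intervals that these chains span. So (a) and (b) give \eqref{local} for $\cS_F$.

Now choose an ultrafilter on the set of finite subalgebras of $Y$ such that, for each point, almost every $F$ contains it. Given walls $h_F\in\cS_F$ for almost every $F$, partition $Y$ according to whether $x\in h_F^+$ for almost every $F$. If both parts are non-empty this is a convex wall. Let $\cS$ be the family of all walls obtained in this way. Finitely many distinct walls in $\cS(x,y)$ come from distinct walls in $\cS_F(x,y)$ for almost every $F$. Conversely, a choice of $h_F\in\cS_F(x,y)$ for almost every $F$ gives a wall in $\cS(x,y)$. Hence $\cS$ satisfies \eqref{local}.

A geodesic crosses a convex wall at most once, so subdividing it turns \eqref{local} into the stated inequalities. Thus $(Y,\cS)$ is a space with walls of intersection number at most $n$. The map $y\mapsto\sigma_y$ to the dual complex $Q$ preserves medians, and $d_Q(\sigma_x,\sigma_y)=|\cS(x,y)|$.

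To see that it is onto, let $\tau$ be a vertex differing from $\sigma_x$ on a finite set $D$ of walls. Finitely many pairwise intersecting convex half-spaces have a common point, by the median argument in the proof of Theorem~\ref{hulls}. Among the points of $\bigcap_{h\in D}\tau(h)$, choose $y$ with $|\cS(x,y)|$ least. Suppose that a wall $k\notin D$ separates $x$ from $y$, and take $y'\in\tau(k)\cap\bigcap_{h\in D}\tau(h)$. Then $\mu(x,y,y')$ contradicts the choice of $y$. So $\sigma_y=\tau$.
\end{proof}

A metric space has \emph{Assouad--Nagata dimension at most $n$} if there is a constant $c$ such that for every $s>0$ it has a cover with the following properties: each set has diameter at most $cs$, each point is in at most $n+1$ sets, and each open ball of radius $s$ lies in one of the sets. See \cite{LS} for equivalent definitions.

\begin{proof}[Proof of Corollary~\ref{nagata}]
Given $r>0$, take $\cS$ from Theorem~\ref{global} and put $\varrho=r/(2\alpha)$. Fix $o\in Y$, let $h^-$ be the side of $h$ containing $o$, and order $\cS$ as above. For $h\le k$ let $\ell(h,k)$ be the largest number of steps in a chain in $\cS$ from $h$ to $k$. Define
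$$G_x(k)=\min_{h\le k}\Big(\frac{d(x,h^-)}{\varrho}-\ell(h,k)\Big).$$
The minimum is over a finite set, and it is a $(1/\varrho)$-Lipschitz function of $x$. We have $G_x(h)\ge G_x(k)+1$ when $h<k$, and $G_x(k)\le0$ when $x\in k^-$. If $x\in k^+$, then every wall in a chain from $h$ to $k$ separates $x$ from all of $h^-$. So $\ell(h,k)\le\alpha(d(x,h^-)/r+1)$, and
\begin{equation}\label{deep}
G_x(k)\ge\frac{d(x,k^-)}{2\varrho}-\alpha\qquad(x\in k^+).
\end{equation}

The walls with $0<G_x(k)<1$ separate $o$ from $x$ and are pairwise incomparable, so there are at most $n$ of them. As $t$ runs through $(0,1)$, the set $B_t(x)=\{k:G_x(k)>t\}$ therefore takes at most $n+1$ values. For $B\subset\cS$ let
$$V_B=\{x: B=B_t(x)\text{ for some }t\in(0,1)\}.$$
These sets cover $Y$, and each point is in at most $n+1$ of them. For each $x$ some $t\in(0,1)$ is at distance at least $1/(2n+2)$ from all the numbers $G_x(k)$. So the open ball of radius $\varrho/(2n+2)$ about $x$ lies in some $V_B$.

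Let $x,y\in V_B$, and suppose that $x\in k^+$ and $y\in k^-$. Then $k\notin B$, so $G_x(k)<1$, and \eqref{deep} gives $d(x,k^-)<2r$. Such walls $k$ form $n$ chains. The walls in one chain all separate $x$ from a single point at distance less than $2r$, so there are at most $3\alpha$ of them. By symmetry $|\cS(x,y)|\le6n\alpha$, whence $d(x,y)\le(6n\alpha+1)\beta r$. This proves the first statement.

An $n$-dimensional CAT(0) cube complex with its $\ell^1$ path metric is a geodesic median space of rank $n$. This metric is bi-Lipschitz to the CAT(0) metric, so the second statement follows.
\end{proof}

\section{Examples}

\begin{ex}
Consider Lemma~\ref{layers} with $m=2$, $a=(0,0)$ and $b=(l,l)$, for subalgebras of the $\ell^1$ plane. In the square $[0,l]^2$ the set $U_0$ contains both sides through $a$. Their join is $b$, so there is a single layer, described by two intervals of rank one. Now take the band $\{(s,t)\in[0,l]^2:|s-t|\le W\}$, with $W$ much larger than $L$ and much smaller than $l$. Here each layer advances by about $W$ in both coordinates, so there are about $l/W$ layers. In both cases the constants of the construction are independent of $l$ and $W$.
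\end{ex}

\begin{ex}\label{hyp}
Infinite dimensional real hyperbolic space is a geodesic coarse median space of rank one. It contains hyperbolic spaces of all finite dimensions, so its asymptotic dimension is infinite. It is therefore not quasi-isometric to any finite dimensional CAT(0) cube complex. Thus Theorem~\ref{hulls} has no global version, and Theorem~\ref{global} does not extend to coarse medians.
\end{ex}

\begin{ex}
Theorem~\ref{hulls} needs the space to be geodesic. The real line with the metric $|x-y|^{1/2}$ and its usual median satisfies (C1) and (C2) in rank one. The hull of $\{0,l\}$ has diameter $\sqrt l$, but a path across it with bounded steps has at least a fixed multiple of $l$ steps. So these hulls are not uniformly quasi-isometric to connected graphs.
\end{ex}

\begin{ex}
Theorem~\ref{global} needs the rank to be finite. The space $L^1[0,1]$ is a geodesic median space containing an isometric copy of $\ell^2$. The vertex set of any CAT(0) cube complex embeds isometrically in an $\ell^1$ space, and $\ell^2$ does not embed quasi-isometrically in $\ell^1$ \cite{KR}. So $L^1[0,1]$ is not quasi-isometric to the vertex set of any CAT(0) cube complex with its combinatorial metric.
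\end{ex}

\end{document}
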